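\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm,enumerate,cite,hyperref}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\A{\mathbb{A}}
\def\dH{\dim_{\mathcal{H}}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{definition}[thm]{Definition}
\numberwithin{equation}{section}

\title[Sharp bounds for projections and dual Furstenberg sets]{Sharp bounds for orthogonal projections, dual Furstenberg sets, and exceptional directions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We find the exact range of $p$ in the $L^p$ estimate for orthogonal projections of a Frostman measure along a Frostman measure of directions, and we solve the dual Furstenberg set problem of Li and Liu for all parameters. Both results come from one incidence inequality for $k$-planes in $\R^d$, which we deduce from the planar theorem of Ren and Wang. It also gives the sharp bounds for Furstenberg sets of $k$-planes and for exceptional sets of projections, in every dimension and codimension.
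\end{abstract}

\maketitle

\section{Introduction}

Let $1\le n<d$ and $k:=d-n$. For $V$ in the Grassmannian $G(d,n)$, let $\pi_V:\R^d\to V$ be the orthogonal projection. By the theorem of Marstrand and Mattila, a Borel set $E$ with $\dH E>n$ has a projection of positive measure for almost every $V$ with respect to the Haar measure $\gamma_{d,n}$. Kaufman's Fourier-analytic argument gives more. Call a nonzero compactly supported measure $\mu$ a Frostman measure of exponent $s$ if
$$\mu(B(x,r))\le Cr^s,\quad\forall\,x,\ \forall\,r>0.$$
If $s>n$, then $\|\pi_V\mu\|_{L^2}^2$ is $\gamma_{d,n}$-integrable. These classical facts can be found in \cite{Mat15}.

D\k{a}browski, Orponen and Villa \cite{DOV22} raised the exponent $2$ to every $p<2+\frac{s-n}{d-s}$. Li and Liu \cite{LL24} then replaced $\gamma_{d,n}$ by a Frostman measure $\nu$ on $G(d,n)$ of exponent $\sigma$. When $s+\sigma>n(k+1)$, their main estimate gives
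\begin{equation}\label{LL}
\int\|\pi_V\mu\|_{L^p}^p\,d\nu(V)<\infty,\qquad 2\le p<p_0(s,\sigma):=2+\frac{s+\sigma-n(k+1)}{d-s}.
\end{equation}
From it they derived an incidence bound, and then partial results on a dual version of the Furstenberg set problem. Here we start from incidences and obtain the optimal exponents in all three problems.

\subsection{$L^p$ estimates of orthogonal projections}
Let $\mathcal D_N$ be the family of dyadic cubes of side $2^{-N}$, and put
$$[\mu]_{p,s}:=\sup_{N\ge0}\ 2^{Ns(p-1)}\sum_{Q\in\mathcal D_N}\mu(Q)^p.$$
This is finite for every Frostman measure of exponent $s$.

\begin{thm}\label{thm-Lp}
Let $0<\sigma\le kn$ and $n(k+1)-\sigma<s<d$. With $i,j$ running over integers, set
$$p_*(s,\sigma):=1+\min_{\substack{1\le i\le n\\ s-n<j\le k}}\frac{ij+\sigma-kn}{\min\{i,\,j+n-s\}}.$$
If $2\le p<p_*(s,\sigma)$ and $\nu$ is a Frostman measure of exponent $\sigma$ on $G(d,n)$, then every finite Borel measure $\mu$ on $[0,1)^d$ satisfies
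$$\int\|\pi_V\mu\|_{L^p}^p\,d\nu(V)\lesssim[\mu]_{p,s}.$$
Conversely, there are Frostman measures $\mu,\nu$ of exponents $s,\sigma$ for which the integral is infinite for every $p\ge p_*(s,\sigma)$.
\end{thm}

To compare this with \eqref{LL}, write $e:=s-n$ and $\omega:=kn-\sigma$, so that $0\le\omega<e<k$. Then
$$\frac{ij-\omega}{\min\{i,j-e\}}\ge\frac{j-\omega}{j-e}\ge\frac{k-\omega}{k-e}=p_0-1,$$
with equality throughout only if $i=1$, $j=k$ and $s\ge d-1$. So \eqref{LL} is optimal for $s\ge d-1$, and it is improved for every $s<d-1$. For example, when $\nu=\gamma_{4,2}$ and $s=5/2$, the range grows from $p<7/3$ to $p<3$.

Li and Liu state their bound in terms of the energy $I_{s_1}(\mu)=\iint|x-y|^{-s_1}d\mu\,d\mu$ and the amplitude $A_{s_2}(\mu)=\sup_x\int|x-y|^{-s_2}d\mu(y)$. That form of their estimate also holds for $2\le p<p_*(s,\sigma)$, because
$$[\mu]_{p,s}\lesssim I_{s_1}(\mu)\,A_{s_2}(\mu)^{p-2}\quad\text{when }s_1+(p-2)s_2=(p-1)s.$$
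We do not treat their refinement for measures with product structure. For projections of Frostman measures onto lines, with $\nu=\gamma_{d,1}$, Yi \cite{Yi26} has recently determined the whole mixed-norm range. Failure at the endpoint is also studied by Vergara \cite{Ver26}.

\subsection{Incidence estimates}
We write points as $x=(a,b)\in\R^k\times\R^n$, and identify $\ell=(M,c)\in\R^{n\times k}\times\R^n$ with the $k$-plane $\{b=Ma+c\}$. After a permutation of coordinates, every element of the affine Grassmannian $\A(d,k)$ has this form with $|M_{ij}|\le1$. These finitely many charts are locally bi-Lipschitz.

All our exponents come from one function. For $0\le\alpha\le k$ and $0\le u\le n$, let
\begin{equation}\label{T}
T(\alpha,u):=kn-\lceil\alpha\rceil(n-\lfloor u\rfloor)+\big(u-\lfloor u\rfloor+\lceil\alpha\rceil-\alpha-1\big)_+.
\end{equation}
Equivalently, with $\alpha_j:=\min\{1,(\alpha-j+1)_+\}$ and $u_i:=\min\{1,(u-i+1)_+\}$,
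\begin{equation}\label{T-sum}
T(\alpha,u)=\sum_{i=1}^n\sum_{j=1}^k\Theta_{ij},\qquad
\Theta_{ij}:=\begin{cases}1,&\alpha_j=0\text{ or }u_i=1,\\(u_i-\alpha_j)_+,&\text{otherwise}.\end{cases}
\end{equation}
Hence $T$ is non-increasing in $\alpha$, non-decreasing in $u$, and upper semicontinuous. For $0<s\le d$ and $0<t\le kn$, define
$$U(s,t):=\min\big\{u:\ (s-k)_+\le u\le\min\{s,n\},\ T(s-u,u)\ge t\big\}.$$
The set on the right contains $\min\{s,n\}$. By the semicontinuity of $T$, the minimum is attained and $U$ is lower semicontinuous.

Let $\delta=2^{-N}$. A nonempty finite family $\mathcal P\subset\mathcal D_N$ is a $(\delta,s,C)$-set if each dyadic cube of side $\varrho\in[\delta,1]$ contains at most $C\varrho^s\#\mathcal P$ of its members. A $\delta$-plane is a dyadic $\delta$-cube in $[-1,1)^{n\times k}\times\R^n$. A cube of planes is incident to a cube $Q\subset\R^d$ if one of its planes meets $Q$.

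\begin{thm}\label{thm-incidence}
Let $0<s\le d$, $0<t\le kn$ and $\epsilon>0$. There is $\eta>0$ such that the following holds for all dyadic $\delta<\eta$ and all integers $\Lambda\ge1$. Let $\mathcal P$ be a $(\delta,s,\delta^{-\eta})$-set in $[0,1)^d$. For each $Q\in\mathcal P$, let $\mathcal T(Q)$ be a $(\delta,t,\delta^{-\eta})$-set of $\delta$-planes incident to $Q$, with $\#\mathcal T(Q)=\Lambda$. Then
$$\#\bigcup_{Q\in\mathcal P}\mathcal T(Q)\ge\delta^{-U(s,t)+\epsilon}\,\Lambda.$$
\end{thm}

For $d=2$ we have $U(s,t)=\min\{s,\frac{s+t}2,1\}$, and this is the theorem of Ren and Wang \cite[Theorem 4.1]{RW23}, which builds on \cite{OS23}. We use that case as a black box.

\subsection{The dual Furstenberg set problem}\label{subsec-dual}
The following notion was introduced in \cite{LL24}. It involves no measurability assumption.

\begin{definition}
We call $\mathcal A\subset\A(d,k)$ an $(s,t)$-Furstenberg set in $\A(d,k)$ if the points $x\in\R^d$ with $\dH\{\ell\in\mathcal A:x\in\ell\}\ge t$ form a set of Hausdorff dimension at least $s$.
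\end{definition}

\begin{thm}\label{thm-dual}
Let $0<s\le d$ and $0<t\le kn$. Every $(s,t)$-Furstenberg set $\mathcal A$ in $\A(d,k)$ satisfies
$$\dH\mathcal A\ge t+U(s,t),$$
and equality holds for some compact $(s,t)$-Furstenberg set.
\end{thm}

For lines in $\R^d$ the answer is
$$t+\max\Big\{s-1,\ \min\Big\{s,\frac{s+t}2,\lceil t\rceil\Big\}\Big\}.$$
For $2$-planes in $\R^4$ and $s=2$, it is $\frac{3t+1}2$ for $t\le1$, then $t+1$ for $1\le t\le3$, and $\frac{3t}2$ for $3<t\le4$.

For $k=d-1$, point-plane duality turns the problem into the usual Furstenberg problem for hyperplanes. This was solved recently by Cs\"ornyei and Stull \cite{CS26} for $t>d-2$, and by Nie \cite{Nie26} for the remaining $t$. For $k<d-1$ there are the bounds of \cite{LL24}, which need $s>n$, and an estimate for lines by Bright, Fu and Ren \cite{BFR24}. Cohen, Shmerkin, Wang and Zakharov \cite{CSWZ26}, building on \cite{OS26}, obtain $t+\min\{s,n\}$ under an additional non-concentration hypothesis near Schubert varieties at every scale.

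Li and Liu expected the extremal sets to come from neighborhoods of arithmetic progressions. This is the case, as the following product version of the Kaufman--Mattila example \cite{KM75} shows; see \cite{Gan25} for its analog in prime fields. Fix integers $N_1<N_2<\cdots$ with $N_{l+1}/N_l\to\infty$. For $\theta\in[0,1]$ let
$$F_\theta:=\Big\{\sum_{m\ge1}\xi_m2^{-m}:\ \xi_m\in\{0,1\},\ \xi_m=0\text{ if }\theta N_l<m\le N_l\text{ for some }l\Big\}.$$
At least $(\theta-o(1))m$ of the first $m$ digits are free. By the mass distribution principle, a product of such sets has dimension at least the sum of the parameters. Given $\alpha$, $u$ and $0\le t\le T(\alpha,u)$, choose $0\le\theta_{ij}\le\Theta_{ij}$ with sum $t$, and put
$$\mathsf A:=\prod_jF_{\alpha_j},\quad\mathsf B:=\prod_iF_{u_i},\quad\mathsf M:=\prod_{i,j}F_{\theta_{ij}},\quad\mathsf C_\pm:=\mathsf B\pm\mathsf M\mathsf A.$$
Each $F_\theta$ lies within $2^{-N_l}$ of $2^{-\lfloor\theta N_l\rfloor}\Z$, and $F_0=\{0\}$. If $u_i<1$, then for each $j$ either $M_{ij}a_j$ vanishes identically or $\theta_{ij}+\alpha_j\le u_i$. So the $i$-th coordinate of a point of $\mathsf C_\pm$ lies within $O(2^{-N_l})$ of $2^{-\lfloor u_iN_l\rfloor}\Z$, and this is trivially true if $u_i=1$. Counting cubes of side $2^{-N_l}$, we get
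\begin{equation}\label{example}
\dH\mathsf C_\pm\le u,\quad\dH(\mathsf M\times\mathsf C_-)\le t+u,\quad\dH(\mathsf A\times\mathsf C_+)\le\alpha+u.
\end{equation}
Take $u=U(s,t)$ and $\alpha=s-u$. The planes $(M,b-Ma)$, $M\in\mathsf M$, pass through $(a,b)\in\mathsf A\times\mathsf B$. Hence $\mathsf M\times\mathsf C_-$ is a compact $(s,t)$-Furstenberg set in $\A(d,k)$ of dimension at most $t+U(s,t)$.

\subsection{Furstenberg sets and exceptional directions}
The method also settles the original Furstenberg problem for $k$-planes, and the exceptional set problem.

\begin{thm}\label{thm-primal}
Let $0<s\le k$ and $0<t\le(k+1)n$. Suppose that $E\subset\R^d$ and that $\dH(E\cap\ell)\ge s$ for all $\ell$ in a subset of $\A(d,k)$ of Hausdorff dimension at least $t$. Then
$$\dH E\ge s+\min\{u\in[0,n]:\ u+T(s,u)\ge t\},$$
and this bound is attained.
\end{thm}

For lines and $t=2m+\tau$, with $m$ an integer and $0<\tau\le2$, the bound is $s+m+\min\{\tau,\frac{s+\tau}2,1\}$. The planes are not required to have distinct directions, so this is not a statement of Kakeya type.

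\begin{thm}\label{thm-exceptional}
Let $E\subset\R^d$ be a Borel set with $\dH E\ge s>0$, and let $(s-k)_+\le u<\min\{s,n\}$. Then
$$\dH\{V\in G(d,n):\dH\pi_VE\le u\}\le T(s-u,u),$$
and this bound is attained.
\end{thm}

Sharpness follows from \eqref{example} with $\theta_{ij}=\Theta_{ij}$. For Theorem \ref{thm-primal} take $\alpha=s$, the planes $\mathsf M\times\mathsf B$, and $E=\mathsf A\times\mathsf C_+$. For Theorem \ref{thm-exceptional} take $\alpha=s-u$, $E=\mathsf A\times\mathsf B$, and $V=\{b=Ma\}^\perp$ with $M\in\mathsf M$.

The exponents in these two theorems were found by Gan \cite{Gan25}, who proved that over prime fields they follow from the planar case. In $\R^d$, Theorem \ref{thm-primal} was known for hyperplanes \cite{RW23,CS26,Nie26}. The corresponding bound for unions of whole planes is due to Zahl \cite{Zah22} and Gan \cite{Gan23}. Theorem \ref{thm-exceptional} was known for $n=1$ and $n=d-1$ by work of Cholak, Cs\"ornyei, Lutz, Lutz, Mayordomo and Stull \cite{CCLLMS}.

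The idea of reducing to the Ren--Wang theorem by generic projections and slices, and of doing so with Kolmogorov complexity, comes from \cite{CCLLMS,CS26}. For general $k$ and $n$ the slope $M$ is a matrix, and only operations on whole rows or columns preserve incidences. Marstrand's theorem does not apply to such a small family of projections. Our main observation is that a generic column of $M$ is the value of an affine map at a generic point. It can therefore be estimated by the incidence inequality itself, for planes of smaller dimension.

\subsection*{Organization.}
Section \ref{sec-complexity} sets up the language. Section \ref{sec-core} contains the main incidence inequality. We deduce Theorem \ref{thm-Lp} in Section \ref{sec-Lp}, Theorems \ref{thm-incidence} and \ref{thm-dual} in Section \ref{sec-dual}, and Theorems \ref{thm-primal} and \ref{thm-exceptional} in Section \ref{sec-other}.

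\subsection*{Notation.}
Logarithms are in base $2$. Constants in $\lesssim$, $\approx$ and $O(\cdot)$ may depend on fixed parameters, but never on $N$. An $\epsilon$-net of an interval is a finite subset that contains the endpoints and has gaps at most $\epsilon$.

\section{Complexity of points and planes}\label{sec-complexity}

\subsection{A calculus without error terms}
Let $K(\cdot|\cdot)$ be prefix-free Kolmogorov complexity relative to an oracle, which is chosen in each application. All objects depend on an integer $N$, which we suppress, and all strings have length $O(N)$. A finite set is \emph{enumerable from $z$} if one fixed algorithm lists its elements, without necessarily halting, when given the oracle, $z$ and $O(\log N)$ further bits. These bits can hold any bounded number of integers of size $O(N)$. We use three standard facts \cite{LV}.
\begin{enumerate}
\item[(K1)] $K(x,y|z)=K(x|z)+K(y|x,z)+O(\log N)$, and $K(x|y,z)\le K(x|z)+O(1)$.
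\item[(K2)] $\sum_x2^{-K(x|z)}\le1$. So at most $2^m$ strings have $K(x|z)\le m$, and every finite set $S\ne\emptyset$ has an element with $K(x|z)\ge\log\#S$. The relation $K(x|z)\le m$ is enumerable.
\item[(K3)] If $x\in S$ and $S$ is enumerable from $z$, then $K(x|z)\le\log\#S+O(\log N)$.
\end{enumerate}

Fix a non-principal ultrafilter on the positive integers. Limits in $N$ are taken along it, and ``for most $N$'' means for a set of $N$ that belongs to it. A \emph{variable} is a sequence, indexed by $N$, of strings of length $O(N)$. Put
$$H(X|Z):=\lim\frac{K(X|Z)}N,\qquad I(X:Y|Z):=H(X|Z)-H(X|Y,Z).$$
By (K1), $H$ obeys the chain rule exactly, and $I$ is symmetric and non-negative. Write $X\preceq Y$ if $H(X|Y)=0$, and call $X,Y$ equivalent if also $Y\preceq X$. As for Shannon entropy, $H(X|Z)$ is increasing in $X$ and decreasing in $Z$ for this order. Moreover, if $X'\preceq(X,Z)$ and $Y'\preceq(Y,Z)$, then
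\begin{align}
I(X':Y'|Z)&\le I(X:Y|Z),\label{data}\\
I(X:Y|Z)&=I(X:Y'|Z)+I(X:Y|Y',Z).\label{chain}
\end{align}
Facts (K1)--(K3) survive when a fixed variable $Z$ is added to every condition. Hence so does every definition and result in this section and the next. We then say that it is used \emph{over $Z$}.

A \emph{point} is a bounded sequence $y$ in some $\R^m$. For $r\ge0$ let $\delta_r:=2^{-\lfloor rN\rfloor}$, and let $y_r\in\delta_r\Z^m$ be obtained by rounding each coordinate of $y$ down. This is a variable. We identify dyadic cubes with their lower corners. By (K3), $y_r\preceq Y$ whenever $y$ can be computed from $Y$ with error $O(\delta_r)$. Likewise
$$H(y_0)=0,\qquad y_r\preceq y_{r'},\qquad H(y_{r'}|y_r)\le m(r'-r)\qquad(r\le r').$$
So $H(y_r|Z)$ and $I(X:y_r|Z)$ are continuous in $r$. We call $y$ \emph{$\alpha$-Frostman up to $R$} if
$$H(y_r)\ge\alpha r,\quad\forall\,r\in[0,R].$$
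Here $R>0$, which forces $\alpha\le m$. We omit ``up to $R$'' when $R$ is clear.

Given a variable $Y$, (K2) provides $G\in\delta_R\Z^m\cap[0,1)^m$ with $H(G|Y)=mR$. We call $G$ \emph{generic for $Y$}. It is $m$-Frostman over $Y$, and $I(G:Y)=0$. By \eqref{data} and \eqref{chain}, adding $G$ to the condition does not change $H(Y'|Y'')$ when $Y',Y''\preceq Y$.

\subsection{Generic projections and slices}
The next lemma is a form of the projection and slicing theorems of Marstrand and Mattila; compare \cite[Section 2]{CS26}.

\begin{lem}\label{lem-Marstrand}
Let $y=(y',y'')\in\R^{d_1}\times\R^{d_2}$ be $\alpha$-Frostman up to $R$. Let $G$ be a $d_1\times d_2$ matrix generic for $y_R$, and $w:=y'-Gy''$. Then
\begin{enumerate}[(i)]
\item $w$ is $\min\{\alpha,d_1\}$-Frostman over $G$;
\item if $\alpha\ge d_1$, then $y''$ is $(\alpha-d_1)$-Frostman over $(G,w_R)$.
\end{enumerate}
\end{lem}

\begin{proof}
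The lemma is trivial if $d_1d_2=0$. Otherwise we claim that, for $0\le r_1\le r_2\le R$,
\begin{equation}\label{profile}
H(w_{r_2}|y_{r_1},G)\ge\min_{r_1\le r\le r_2}\big\{H(y_r|y_{r_1})+d_1(r_2-r)\big\}.
\end{equation}
The case $r_1=0$ gives (i). The case $r_2=R$ gives
$$\begin{aligned}H(y_{r_1}|w_R,G)&=H(y_{r_1})+H(w_R|y_{r_1},G)-H(w_R|G)\\&\ge\min_{r_1\le r\le R}\{H(y_r)-d_1r\},\end{aligned}$$
and (ii) follows because $y_{r_1}\preceq(y''_{r_1},w_R,G)$.

The left side of \eqref{profile} equals $H(y_{r_2}|y_{r_1})-H(y_{r_2}|w_{r_2},y_{r_1},G)$. So we must show that
\begin{equation}\label{fibre}
H(y_{r_2}|w_{r_2},y_{r_1},G)\le D:=\max_{r_1\le r\le r_2}\big\{H(y_{r_2}|y_r)-d_1(r_2-r)\big\}.
\end{equation}
Let $\delta:=\delta_{r_2}$ and let $\Sigma$ be an $\epsilon$-net of $[r_1,r_2]$. Let $S$ be the set of $z\in\delta\Z^{d_1+d_2}$ such that $z_{r_1}=y_{r_1}$ and
$$K(z|z_r)\le(D+d_1(r_2-r)+\epsilon)N,\quad\forall\,r\in\Sigma.$$
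It is enumerable from $y_{r_1}$, and contains $y_{r_2}$ for most $N$. By (K2), a ball of radius $\varrho\ge\delta$ contains at most $2^{(D+O(\epsilon))N}(\varrho/\delta)^{d_1}$ points of $S$.

Fix a large integer $C$. For a matrix $g$ with entries in $\delta_R\Z\cap[0,1)$, let
$$S(g):=\{z\in S:\ |(z'-y'_{r_2})-g(z''-y''_{r_2})|\le2C\delta\}.$$
A point $z$ at distance $\varrho\ge\delta$ from $y_{r_2}$ lies in $S(g)$ for a proportion $\lesssim(\delta/\varrho)^{d_1}$ of these matrices. Indeed, if $\varrho/\delta$ is large and this happens at all, then some coordinate of $z''-y''_{r_2}$ has size $\gtrsim\varrho$. Given the other columns of $g$, the corresponding column is then confined to a ball of radius $O(\delta/\varrho)$.

Summing over dyadic $\varrho$, the mean of $\#S(g)$ is at most $2^{(D+O(\epsilon))N}$. So, for a suitable constant $C'$, the matrices with $\#S(g)>2^{\lceil(D+C'\epsilon)N\rceil}$ have proportion at most $2^{-\epsilon N}$. They are enumerable from $y_{r_2}$. By (K3) and genericity, $G$ is not one of them for most $N$. Finally, the set
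$$\{z\in S:\ |z'-Gz''-w_{r_2}|\le C\delta\}$$
contains $y_{r_2}$, lies in $S(G)$, and is enumerable from $(w_{r_2},y_{r_1},G)$. Applying (K3) and letting $\epsilon\to0$ gives \eqref{fibre}.
\end{proof}

\subsection{Incidences}
An \emph{incidence} in $\R^k\times\R^n$ is a pair of points $x=(a,b)$ and $\ell=(M,c)$ with $b=Ma+c$ for every $N$. For $r\le R$, the variables $x_r$ and $a_r$ are equivalent over $\ell_R$, and $\ell_r$ and $M_r$ are equivalent over $x_R$. The Ren--Wang theorem takes the following form; similar translations are used in \cite{CS26}.

\begin{lem}\label{lem-RW}
Let $(x,\ell)$ be an incidence in $\R\times\R$, and $s,t>0$. If $x$ is $s$-Frostman and $M$ is $t$-Frostman over $x_R$, both up to $R$, then
$$I(x_R:\ell_R)\ge\min\{s,\tfrac{s+t}2,1\}\,R.$$
\end{lem}

\begin{proof}
After rational affine changes of $a$ and of $b$, we may assume $x\in[0,1)^2$ and $|M|<1$. Put $\delta:=\delta_R$ and $h:=H(\ell_R|x_R)\ge tR$. Fix $0<\epsilon<h$ and an $\epsilon$-net $\Sigma$ of $[0,R]$, and let $\Lambda:=2^{\lfloor(h-\epsilon)N\rfloor}$. For a dyadic $\delta$-square $Q\subset[0,1)^2$, let $\mathcal T(Q)$ consist of the $\delta$-planes $P$ incident to $Q$ with
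$$K(P)\le(H(\ell_R)+\epsilon)N,\qquad K(P|P_r,Q)\le(h-tr+\epsilon)N\quad(r\in\Sigma).$$
Let $\mathcal P$ consist of the squares with
$$\#\mathcal T(Q)\ge\Lambda,\qquad K(Q|Q_r)\le(H(x_R)-sr+\epsilon)N\quad(r\in\Sigma).$$
Then $\mathcal T(Q)$ is enumerable from $Q$, and $\mathcal P$ is enumerable. For most $N$ we have $\ell_R\in\mathcal T(x_R)$, and so $\#\mathcal T(x_R)\ge\Lambda$ by (K3). Hence $x_R\in\mathcal P$, and $\#\mathcal P\ge2^{(H(x_R)-\epsilon)N}$ by (K3) again.

Keep exactly $\Lambda$ members of $\mathcal T(Q)$ for each $Q\in\mathcal P$. By (K2), they form a $(\delta,t,2^{O(\epsilon)N})$-set, $\mathcal P$ is a $(\delta,s,2^{O(\epsilon)N})$-set, and there are at most $2^{(H(\ell_R)+\epsilon)N}$ $\delta$-planes in total. Given $\epsilon'>0$, the Ren--Wang theorem applies once $\epsilon$ is small, and yields
$$H(\ell_R)+\epsilon\ge h-\epsilon+\big(\min\{s,\tfrac{s+t}2,1\}-\epsilon'\big)R.$$
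Since $I(x_R:\ell_R)=H(\ell_R)-h$, the lemma follows.
\end{proof}

We will also magnify the cube $x_r$ to unit size. This produces the incidence
$$x^{(r)}:=\frac{x-x_r}{\delta_r},\qquad\ell^{(r)}:=(M,c^{(r)}),\qquad c^{(r)}:=\frac{c+Ma_r-b_r}{\delta_r}.$$
The variable $(x_r,x^{(r)}_h)$ is equivalent to $x_{r+h}$. For an interval $J=[r,r']$ put
$$\Pi_J:=\big(x_r,\ \ell^{(r)}_{r'-r}\big).$$
It describes the part of the $\delta_{r'}$-neighborhood of $\ell$ inside the cube $x_r$. In particular $\Pi_{[0,r]}$ is equivalent to $\ell_r$, and $\Pi_{[r,r]}$ to $x_r$. We have
$$\delta_{r+h}c^{(r+h)}=\delta_rc^{(r)}+M(a_{r+h}-a_r)-(b_{r+h}-b_r)$$
and $|a_{r+h}-a_r|\lesssim\delta_r$. Therefore, for $0\le h\le r'-r$,
\begin{equation}\label{planks}
\Pi_{[r+h,r']}\preceq(\Pi_{[r,r']},x_{r+h}),\qquad\Pi_{[r,r']}\preceq(\Pi_{[r+h,r']},M_{r'-r}).
\end{equation}

\section{From planar incidences to $k$-planes}\label{sec-core}

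The goal of this section is the following inequality, on which all our results rest.

\begin{thm}\label{thm-core}
Let $0<\alpha\le k$ and $0\le u\le n$. Let $(x,\ell)$ be an incidence in $\R^k\times\R^n$ such that $a$ is $\alpha$-Frostman up to $R$ over $\ell_R$.
\begin{enumerate}[(A)]
\item Suppose $x_R\preceq X$ and $I(X:\ell_R|\ell_r)\le u(R-r)$ for all $r\in[0,R]$. Then
$$H(\ell_R|\ell_r,X)\le T(\alpha,u)(R-r),\quad\forall\,r\in[0,R].$$
\item Suppose $I(x_R:\ell_R)<uR$. Then there is $r\in(0,R]$ with
$$H(\ell_r|x_R)\le T(\alpha,u)\,r\quad\text{and}\quad H(\ell_r)<(u+T(\alpha,u))\,r.$$
\end{enumerate}
\end{thm}

For each $k$, (A) implies (B). Indeed, let $r$ minimize $I(x_R:\ell_r)-ur$ on $[0,R]$. The minimum is negative, so $r>0$. By \eqref{chain}, $I(x_R:\ell_r|\ell_\rho)\le u(r-\rho)$ for all $\rho\le r$. Now (A), with $r$ in place of $R$ and $X=x_R$, gives the first inequality in (B). Adding $I(x_R:\ell_r)<ur$ gives the second.

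Say that an incidence has \emph{type $(\alpha,t)$} up to $R$ if $a$ is $\alpha$-Frostman over $\ell_R$ and $M$ is $t$-Frostman over $x_R$, both up to $R$. It then has the same type up to every smaller $R$.

\subsection{Lines}

\begin{lem}\label{lem-lines}
Let $m\ge0$ be an integer and $\phi,\tau\in(0,1]$. An incidence in $\R\times\R^n$ of type $(\phi,m+\tau)$ satisfies
$$I(x_R:\ell_R)\ge(m+\min\{1,\phi+\tau\})R.$$
\end{lem}

\begin{proof}
First let $n=1$, so that $m=0$. Put $\beta:=\inf_{0<r\le R}I(x_r:\ell_r)/r$. Since $H(x_r)=I(x_r:\ell_r)+H(x_r|\ell_r)$, the point $x$ is $(\beta+\phi)$-Frostman. Lemma \ref{lem-RW}, applied up to each $r\le R$, gives
$$\beta\ge\min\Big\{\beta+\phi,\frac{\beta+\phi+\tau}2,1\Big\}.$$
As $\phi>0$, it follows that $\beta\ge\min\{1,\phi+\tau\}$.

In general $n\ge m+1$. For $1\le n'\le n$, let $G$ be an $n'\times(n-n')$ matrix generic for $(x_R,\ell_R)$, and let $\Phi(y',y''):=y'-Gy''$. Then
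$$\tilde x:=(a,\Phi b),\qquad\tilde\ell:=(\Phi M,\Phi c)$$
is an incidence in $\R\times\R^{n'}$, with $\tilde x_R\preceq(x_R,G)$ and $\tilde\ell_R\preceq(\ell_R,G)$. By Lemma \ref{lem-Marstrand}(i) over $x_R$, it has type $(\phi,\min\{m+\tau,n'\})$ over $G$. By \eqref{data}, $I(\tilde x_R:\tilde\ell_R|G)\le I(x_R:\ell_R)$. Taking $n'=m+1$ reduces the lemma to the case $n=m+1$, and so proves it for $m=0$.

We proceed by induction on $m$. Let $n=m+1\ge2$ and use the same construction with $n'=m$. The induction hypothesis, with $m-1$ and $\tau=1$, gives
$$I(x_R:\tilde\ell_R|G)\ge mR.$$
The last coordinates of $b,M,c$ give a planar incidence $b''=M''a+c''$. By Lemma \ref{lem-Marstrand}(ii), $M''$ is $\tau$-Frostman over $(x_R,G,(\Phi M)_R)$, and this variable determines $\tilde\ell_R$. Also $a$ is $\phi$-Frostman over $(\ell_R,G)$. So the planar incidence has type $(\phi,\tau)$ over $(\tilde\ell_R,G)$, and
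$$I(x_R:\ell_R|\tilde\ell_R,G)\ge\min\{1,\phi+\tau\}R.$$
By \eqref{chain}, the left sides of the last two displays add up to $I(x_R:\ell_R)$.
\end{proof}

\subsection{General planes}
We prove Theorem \ref{thm-core} by induction on $k$. Assume that it holds, over every variable, for all smaller positive values of $k$. For $k=1$ this assumes nothing. In the first two steps, $1\le j\le k$ and $m\ge0$ are integers and $\phi,\tau\in(0,1]$.

\medskip\noindent\textbf{Step 1.} \emph{Let $M\in\R^{n\times j}$ be $(jm+\tau)$-Frostman up to $R$, and let $v\in\R^{j-1}$ be generic for $M_R$. Then $M\binom v1$ is $(m+\tau)$-Frostman over $v$.}

This is a form of the theorem on unions of planes in \cite{Zah22,Gan23}. It is trivial for $j=1$. Let $j\ge2$, and note that $m\le n-1$. Read $M$ as a $(j-1)$-plane $\ell$, whose intercept is the last column. With $b:=M\binom v1$ and $x:=(v,b)$ we get an incidence in $\R^{j-1}\times\R^n$, in which $v$ is $(j-1)$-Frostman over $\ell_R$.

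If the claim fails, then $H(b_{R'}|v)<uR'$ for some $0<R'\le R$ and some $u\in[m,m+\tau)$. Since $I(v:M_R)=0$,
$$I(x_{R'}:\ell_{R'})\le I(v,b_{R'}:M_{R'})\le H(b_{R'}|v)<uR'.$$
For planes of dimension $j-1$, formula \eqref{T} gives $T(j-1,u)=(j-1)m$. So (B) provides $r>0$ with
$$H(M_r)<(u+(j-1)m)r<(jm+\tau)r,$$
a contradiction.

\medskip\noindent\textbf{Step 2.} \emph{An incidence in $\R^j\times\R^n$ of type $(j-1+\phi,\,jm+\tau)$ satisfies $I(x_R:\ell_R)\ge(m+\min\{1,\phi+\tau\})R$.}

Let $v\in\R^{j-1}$ be generic for $(x_R,\ell_R)$. Write $a=(a',a'')\in\R^{j-1}\times\R$, and put $w:=a'-va''$ and $Z:=(v,w_R)$. Since $a=\binom w0+a''\binom v1$, the pair
$$\tilde x:=(a'',b),\qquad\tilde\ell:=\Big(M\tbinom v1,\ c+M\tbinom w0\Big)$$
is an incidence in $\R\times\R^n$. We have $\tilde\ell_R\preceq(\ell_R,Z)$ and $(\tilde x_R,Z)\preceq(x_R,v)$.

By Lemma \ref{lem-Marstrand}(ii) over $\ell_R$, the point $a''$ is $\phi$-Frostman over $(\ell_R,Z)$. By Step 1 over $x_R$, the slope $M\binom v1$ is $(m+\tau)$-Frostman over $(x_R,v)$. So $(\tilde x,\tilde\ell)$ has type $(\phi,m+\tau)$ over $Z$. The claim follows from Lemma \ref{lem-lines}, because \eqref{data} and \eqref{chain} give
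$$I(\tilde x_R:\tilde\ell_R|Z)\le I(x_R:\ell_R|v,w_R)\le I(x_R:\ell_R|v)=I(x_R:\ell_R).$$

\medskip\noindent\textbf{Step 3.} \emph{Proof of \textup{(A)}.}

We may assume $u<n$, since $T(\alpha,n)=kn$. Write $\alpha=j-1+\phi$ and $u=m+\gamma$ with $j=\lceil\alpha\rceil$ and $m=\lfloor u\rfloor$. Then
$$T(\alpha,u)=(k-j)n+jm+(\gamma-\phi)_+.$$
Split $a=(a',a'')\in\R^j\times\R^{k-j}$, and $M=(M',M'')$ accordingly. Let $G$ be a $j\times(k-j)$ matrix generic for $(X,\ell_R)$. Replace $a'$ by $a'-Ga''$ and $M''$ by $M''+M'G$, and work over $G$. This preserves the incidence and all quantities in (A). By Lemma \ref{lem-Marstrand}(i) we may therefore assume that $a'$ is $\alpha$-Frostman over $\ell_R$.

Suppose the conclusion fails at $r=r_0$. Since $H(M''_R|M''_{r_0})\le(k-j)n(R-r_0)$, there is $\tau$ with $(\gamma-\phi)_+<\tau\le1$ and
$$H(M'_R|M'_{r_0},M''_R,X)>(jm+\tau)(R-r_0).$$
Let $\rho$ minimize $H(M'_\rho|M''_R,X)-(jm+\tau)\rho$ on $[r_0,R]$. Then $L:=R-\rho>0$, and
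\begin{equation}\label{good-block}
H(M'_{\rho+h}|M'_\rho,M''_R,X)\ge(jm+\tau)h,\quad\forall\,h\in[0,L].
\end{equation}
Put $Z:=(\ell_\rho,M''_R)$ and consider the incidence in $\R^j\times\R^n$ given by
$$\tilde\ell:=\Big(\frac{M'-M'_\rho}{\delta_\rho},\frac{c-c_\rho}{\delta_\rho}\Big),\qquad\tilde x:=\Big(a',\frac{b-M''a''-M'_\rho a'-c_\rho}{\delta_\rho}\Big).$$
Here $\tilde x$ is bounded because it lies on $\tilde\ell$. The formulas show that $(\tilde\ell_L,Z)\preceq\ell_R$ and $\tilde x_L\preceq(X,Z)$. Moreover $(X,Z)$ is equivalent to the condition in \eqref{good-block}. So $(\tilde x,\tilde\ell)$ has type $(\alpha,jm+\tau)$ up to $L$ over $Z$. Step 2, \eqref{data} and \eqref{chain} now give
$$\begin{aligned}(m+\min\{1,\phi+\tau\})L&\le I(\tilde x_L:\tilde\ell_L|Z)\le I(X:\ell_R|Z)\\&\le I(X:\ell_R|\ell_\rho)\le(m+\gamma)L.\end{aligned}$$
This is impossible, as $\gamma<1$ and $\gamma<\phi+\tau$. Theorem \ref{thm-core} is proved.

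\section{From incidence to $L^p$ estimates}\label{sec-Lp}

We turn to Theorem \ref{thm-Lp}. Recall that $e=s-n$ and $\omega=kn-\sigma$ satisfy $0\le\omega<e$. Put $q:=p-1$ and $q_*:=p_*(s,\sigma)-1$. Until Subsection \ref{subsec-sharp} we assume $1\le q<q_*$.

Splitting $\nu$ among the charts, we regard it as a measure on matrices with $|M_{ij}|\le1$, where $V=\{b=Ma\}^\perp$. Then $\pi_V$ differs from $\pi_M(a,b):=b-Ma$ by a uniformly bi-Lipschitz linear map, so we work with $\pi_M$.

The exponent $p_*$ is related to $T$ by
\begin{equation}\label{numerology}
\sigma-T(e+\lambda,n-\lambda)\ge q_*\lambda,\qquad0<\lambda\le\min\{n,k-e\}.
\end{equation}
To see this, let $i=\lceil\lambda\rceil$ and $j=\lceil e+\lambda\rceil$. By \eqref{T}, the left side divided by $\lambda$ is
$$\min\Big\{\frac{ij-\omega}\lambda,\ \frac{(i-1)(j-1)+e-\omega}\lambda+2\Big\}.$$
With $i,j$ fixed, this does not increase when $\lambda$ is raised to $\bar\lambda:=\min\{i,j-e\}$. There the first term is the smaller one, because $(i-\bar\lambda)+(j-e-\bar\lambda)<1$. That term is at least $q_*$ by definition.

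\subsection{A single incidence}

\begin{prop}\label{prop-Lp}
Let $(x,\ell)$ be an incidence, and let $A,B$ be real numbers such that
$$H(x_1|x_r)\le A-sr,\qquad H(M_1|M_r)\le B-\sigma r,\qquad\forall\,r\in[0,1].$$
Then $q\,(n+H(x_1|\ell_1)-A)\le B-H(M_1|x_1)$.
\end{prop}

\begin{proof}
For $J=[r,r']\subset[0,1]$ and $L\in[0,1]$, define
$$\Gamma(J):=H(x_1|\Pi_J)+sr+n|J|-A,\qquad\Delta(L):=\sigma L-H(M_L|x_1).$$
By \eqref{planks}, $\Gamma$ is continuous in $(r,r')$. The hypotheses give
\begin{equation}\label{ends}
\Gamma([r,r])\le0,\qquad\Delta(L)\le B-H(M_1|x_1).
\end{equation}
We have to show that $q\,\Gamma([0,1])\le B-H(M_1|x_1)$.

Let $\lambda>0$ and let $J=[r,r']$ maximize $\Gamma(J)-\lambda|J|$. Suppose $L:=|J|>0$, and let $0\le h\le L$. Comparing $J$ with $[r+h,r']$ and using \eqref{planks}, we get
$$(e+\lambda)h\le H(x_1|\Pi_J)-H(x_1|\Pi_J,x_{r+h})=H(x^{(r)}_h|\ell^{(r)}_L,x_r).$$
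Comparing $J$ with $[r,r'-h]$, we get
$$I(x_1:\ell^{(r)}_L|\ell^{(r)}_{L-h},x_r)\le(n-\lambda)h.$$
In particular $\lambda\le\min\{n,k-e\}$. These are the hypotheses of Theorem \ref{thm-core}(A) over $x_r$, for the incidence $(x^{(r)},\ell^{(r)})$ with $R=L$ and $X=x_1$. So $H(M_L|M_{L'},x_1)\le T(e+\lambda,n-\lambda)(L-L')$ for $L'\le L$. By \eqref{numerology},
\begin{equation}\label{gain}
\Delta(L)-\Delta(L')\ge q_*\lambda(L-L'),\qquad0\le L'\le L.
\end{equation}
This is also true, trivially, when $L=0$.

Now take $\lambda_i:=\epsilon(q_*/q)^i$ for $i\ge0$, with maximizers $J_i$ of length $L_i$. By maximality,
$$\lambda_i(L_i-L_{i+1})\le\Gamma(J_i)-\Gamma(J_{i+1})\le\lambda_{i+1}(L_i-L_{i+1}).$$
Hence $L_{i+1}\le L_i$. Since $q\lambda_{i+1}=q_*\lambda_i$, \eqref{gain} gives
$$q\,(\Gamma(J_i)-\Gamma(J_{i+1}))\le\Delta(L_i)-\Delta(L_{i+1}).$$
Once $\lambda_i>n$ we have $L_i=0$, so that $\Gamma(J_i)\le0=\Delta(L_i)$. Summing over $i$ gives $q\,\Gamma(J_0)\le\Delta(L_0)$. Finally $\Gamma([0,1])\le\Gamma(J_0)+\epsilon$. We conclude by using \eqref{ends} and letting $\epsilon\to0$.
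\end{proof}

\subsection{A single scale}
We show that for every $\epsilon>0$, uniformly over measures $\mu$ on $[0,1)^d$ with $[\mu]_{p,s}\le1$,
\begin{equation}\label{single-scale}
\iint\Big(2^{nN}\pi_M\mu\big(B(c,2^{-N})\big)\Big)^p\,dc\,d\nu(M)\lesssim_\epsilon2^{\epsilon N}.
\end{equation}
Such measures have mass at most $1$. So if \eqref{single-scale} fails, then for infinitely many $N$ there is a measure $\mu$, depending on $N$, for which the left side exceeds $2^{\epsilon N}$. Choose the ultrafilter to contain this set of $N$.

Write $P=P'\times P''$ for dyadic cubes of side $2^{-N}$ in $\R^{n\times k}\times\R^n$. The left side of \eqref{single-scale} is
$$\lesssim2^{nqN}\sum_P\nu(P')\Big(\sum_{Q\in\mathcal D_N\text{ incident to }P}\mu(Q)\Big)^p.$$
If $C$ is large, cubes $P'$ or $Q$ of mass below $2^{-CN}$ contribute $O(1)$. By dyadic pigeonholing we find integers $A_N,B_N,g_N=O(N)$ and families $\mathcal Q,\mathcal L$ with the following properties. Each $Q\in\mathcal Q$ has $\mu(Q)\approx2^{-A_N}$. Each $P\in\mathcal L$ has $\nu(P')\approx2^{-B_N}$ and is incident to $\approx2^{g_N}$ cubes of $\mathcal Q$. Moreover
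$$2^{\epsilon N}\le N^{O(1)}\,2^{nqN-B_N+p(g_N-A_N)}\,\#\mathcal L.$$
Let the oracle list $\mathcal Q$ and $\mathcal L$ for every $N$. By (K2), pick $P\in\mathcal L$ with $K(P)\ge\log\#\mathcal L$, and then an incident $Q\in\mathcal Q$ with $K(Q|P)\ge g_N-O(1)$. Pick $\ell\in P$ and $x\in Q\cap\ell$. With $A':=\lim A_N/N$ and $B:=\lim B_N/N$, we obtain
\begin{equation}\label{too-large}
\epsilon\le nq-B+H(\ell_1)+pH(x_1|\ell_1)-pA'.
\end{equation}

Fix $r\in[0,1]$. A cube of side $\delta_r$ contains $\lesssim\delta_r^\sigma2^{B_N}$ of the cubes $P'$. So $H(M_1|M_r)\le B-\sigma r$ by (K3). Next, suppose the cube $x_r$ contains $\approx2^{h_N}$ cubes of $\mathcal Q$, with $h_N$ an integer. Since $[\mu]_{p,s}\le1$, there are $\lesssim\delta_r^{sq}2^{p(A_N-h_N)}$ dyadic $\delta_r$-cubes with this property. Two applications of (K3) give
$$H(x_1)+qH(x_1|x_r)=H(x_r)+pH(x_1|x_r)\le pA'-sqr.$$
So Proposition \ref{prop-Lp} applies with $A:=(pA'-H(x_1))/q$. Since
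$$H(\ell_1)+H(x_1|\ell_1)=H(x_1)+H(M_1|x_1),$$
the right side of \eqref{too-large} equals
$$q\,(n+H(x_1|\ell_1)-A)+H(M_1|x_1)-B\le0.$$
This contradiction proves \eqref{single-scale}.

\subsection{Summing the scales}
By homogeneity assume $[\mu]_{p,s}=1$. For $p_1>p$, define $s_1<s$ by $s_1(1-1/p_1)=s(1-1/p)$. Then $[\mu]_{p_1,s_1}\le1$, because the $\ell^{p_1}$ norm is at most the $\ell^p$ norm. As $p_1\downarrow p$ we have $s_1\uparrow s$ and $p_*(s_1,\sigma)\to p_*(s,\sigma)$. Indeed, if $e$ is an integer, the extra terms with $j=e$ tend to infinity. So we may fix $p_1>p$ such that \eqref{single-scale} holds with $(p_1,s_1)$.

Let $\psi\ge0$ be smooth, with integral $1$ and support in the unit ball of $\R^n$. Let $f_N(M,\cdot)$ be the convolution of $\pi_M\mu$ with $2^{nN}\psi(2^N\cdot)$. Then
$$\|f_N\|_{L^{p_1}(d\nu\,dc)}\lesssim_\epsilon2^{\epsilon N}.$$

By H\"older's inequality $[\mu]_{2,s}\le1$, so $I_{s'}(\mu)\lesssim1$ for every $0<s'<s$. We now use Falconer's classical estimate (\cite{Fal82}; see \cite[Section 5.3]{Mat15}):
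$$\int\!\!\int_V|\hat\mu(\xi)|^2(1+|\xi|)^{2\eta}\,d\mathcal H^n(\xi)\,d\nu(V)\lesssim I_{s'}(\mu),\quad0<2\eta<s'+\sigma-n(k+1).$$
By Plancherel, it gives $\|f_{N+1}-f_N\|_{L^2(d\nu\,dc)}\lesssim2^{-\eta N}$ for some $\eta>0$. Since $2\le p<p_1$, H\"older's inequality with $\epsilon$ small shows that
$$\|f_0\|_{L^p}+\sum_{N\ge0}\|f_{N+1}-f_N\|_{L^p}\lesssim1.$$
The $L^p$ limit of $f_N$ is the density of $\pi_M\mu$ for $\nu$-almost every $M$. This proves the estimate in Theorem \ref{thm-Lp}.

\subsection{Sharpness}\label{subsec-sharp}
Let $(i,j)$ attain the minimum in the definition of $p_*$, and put $\beta:=\min\{i,j-e\}$. Let $\mu$ be the product of three compactly supported probability measures:
\begin{itemize}
\item in $a$, an Ahlfors regular measure of dimension $e+\beta$ on $\R^j\times\{0\}$;
\item in the first $n-i$ coordinates of $b$, normalized Lebesgue measure on a cube;
\item in the last $i$ coordinates of $b$, an Ahlfors regular measure of dimension $i-\beta$ (a point mass if $\beta=i$), with support $F$.
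\end{itemize}
Then $\mu$ is Frostman of exponent $s$. Let $M^\circ$ be the block of $M$ formed by its last $i$ rows and first $j$ columns. Let $\nu$ be the product of an Ahlfors regular measure of dimension $ij-\omega>0$ in $M^\circ$, with $0$ in its support, and Lebesgue measure on a cube in the other entries. Then $\nu$ is Frostman of exponent $\sigma$.

If $|M^\circ|\le\delta$, the last $i$ coordinates of $b-Ma$ lie within $O(\delta)$ of $F$. So $\pi_M\mu$ is supported on a set of measure $\lesssim\delta^\beta$. By H\"older's inequality, for $p\ge p_*$,
$$\int_{|M^\circ|\le\delta}\|\pi_M\mu\|_{L^p}^p\,d\nu(M)\gtrsim\delta^{ij-\omega-\beta(p-1)}\ge1.$$
The $\nu$-measure of the domain tends to $0$ with $\delta$, so the full integral is infinite.

\section{From incidence to dual Furstenberg}\label{sec-dual}

Theorems \ref{thm-incidence} and \ref{thm-dual} are both consequences of the next proposition. From here on, Frostman conditions are up to $1$ unless stated otherwise.

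\begin{prop}\label{prop-dual}
Let $(x,\ell)$ be an incidence and $s,t>0$. If $x$ is $s$-Frostman and $M$ is $t$-Frostman over $x_1$, then $I(x_1:\ell_1)\ge U(s,t)$.
\end{prop}

\begin{proof}
Suppose $I(x_1:\ell_1)<u<U(s,t)$. Then $0<u<\min\{s,n\}$. Put
$$f(r):=I(x_r:\ell_1)-ur,\qquad g(r):=H(x_r|\ell_1)-(s-u)r,$$
so that $f+g\ge0$. Let $r'$ be the least minimizer of $f$ on $[0,1]$. Then $f(r')<0$, and hence $g(r')>0=g(0)$. Let $r$ minimize $g$ on $[0,r']$. Then $L:=r'-r>0$.

We have $\ell^{(r)}_L\preceq(\ell_1,x_r)$. So the choice of $r$ and $r'$ gives
\begin{align*}
H(x^{(r)}_h|\ell^{(r)}_L,x_r)&\ge H(x_{r+h}|x_r,\ell_1)\ge(s-u)h,\qquad0\le h\le L,\\
I(x^{(r)}_L:\ell^{(r)}_L|x_r)&\le I(x_{r'}:\ell_1|x_r)<uL.
\end{align*}
The first line forces $s-u\le k$. By Theorem \ref{thm-core}(B) over $x_r$, there is $h\in(0,L]$ with
$$th\le H(M_h|x_{r'})\le T(s-u,u)\,h.$$
This contradicts $u<U(s,t)$.
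\end{proof}

\subsection{Discretized sets}
Suppose Theorem \ref{thm-incidence} fails. Then there are counterexamples at $\delta=2^{-N}$ for infinitely many $N$, with $\eta\to0$. Let the ultrafilter contain these $N$, and let the oracle list the counterexamples. By (K2), pick $Q\in\mathcal P$ with $K(Q)\ge\log\#\mathcal P$, and $P\in\mathcal T(Q)$ with $K(P|Q)\ge\log\Lambda$. Pick $\ell\in P$ and $x\in Q\cap\ell$. The non-concentration conditions and (K3) give
$$H(x_1|x_r)\le H(x_1)-sr,\qquad H(\ell_1|\ell_r,x_1)\le H(\ell_1|x_1)-tr.$$
So the hypotheses of Proposition \ref{prop-dual} hold. But (K3) also gives
$$I(x_1:\ell_1)=H(\ell_1)-H(\ell_1|x_1)\le U(s,t)-\epsilon,$$
a contradiction.

\subsection{Hausdorff dimension}
Regard $y\in\R^m$ as a constant sequence. For an oracle $O$, put $\dim^O(y):=\liminf_{N\to\infty}K^O(y_1)/N$, where this is the ordinary lower limit. The point-to-set principle of J.~Lutz and N.~Lutz \cite{LL18} says that every nonempty $F\subset\R^m$ satisfies
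$$\dH F=\min_O\ \sup_{y\in F}\ \dim^O(y).$$
An oracle attaining the minimum is called a Hausdorff oracle for $F$. Whatever the ultrafilter, $\dim^O(y)\ge\alpha$ implies that $y$ is $\alpha$-Frostman relative to $O$. Similarly, if the binary digits of a vector $z$ are added to the oracle, then $\dim^{O,z}(y)\ge\alpha$ implies that $y$ is $\alpha$-Frostman over $z_1$ relative to $O$.

Let $\mathcal A$ be an $(s,t)$-Furstenberg set in $\A(d,k)$. Hausdorff dimension is stable under finite unions, so we may assume that $\mathcal A$ lies in one chart. Let $O$ be a Hausdorff oracle for $\mathcal A$, and let $0<s'<s$ and $0<t'<t$. Applying the principle twice, we find a point $x$ with $\dim^O(x)>s'$, and then a plane $\ell=(M,c)\in\mathcal A$ through $x$ with $\dim^{O,x}(M)>t'$. Choose the ultrafilter so that $H(\ell_1)=\dim^O(\ell)$. By Proposition \ref{prop-dual},
$$\dH\mathcal A\ge H(\ell_1)=H(\ell_1|x_1)+I(x_1:\ell_1)\ge t'+U(s',t').$$
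Let $s'\to s$ and $t'\to t$, and use the lower semicontinuity of $U$. Together with the example in Subsection \ref{subsec-dual}, this proves Theorem \ref{thm-dual}.

\section{From incidence to Furstenberg sets and exceptional directions}\label{sec-other}

Sharpness of Theorems \ref{thm-primal} and \ref{thm-exceptional} was shown in the introduction, so only the inequalities remain. As before, we work in one chart.

\subsection{Furstenberg sets}
Let $u_0:=\dH E-s\ge0$. We may assume $u_0<n$. Let $O$ be a Hausdorff oracle for $E$. Fix $0<t'<t$, $u\in(u_0,n)$, and $0<s'<s$ with $s-s'<u-u_0$. Choose a plane $\ell$ of the family with $\dim^O(\ell)>t'$. Then choose $x=(a,b)\in E\cap\ell$ with $\dim^{O,\ell}(a)>s'$, and an ultrafilter with $H(x_1)=\dim^O(x)$. We have
$$I(x_1:\ell_1)\le\dH E-s'<u.$$
Since $\ell$ is $t'$-Frostman, Theorem \ref{thm-core}(B) gives $t'<u+T(s',u)$. Let $t'\to t$ and $u\to u_0$, so that $s'\to s$. The upper semicontinuity of $T$ gives $u_0+T(s,u_0)\ge t$, which is the bound in Theorem \ref{thm-primal}.

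\subsection{Exceptional directions}
Suppose that the matrices $M$ with $\dH\pi_ME\le u$ form a set of dimension greater than some $t>0$. We must show that $t\le T(s-u,u)$.

Let $0<s'<s$. By Frostman's lemma, $E$ supports a Frostman probability measure $\mu$ of exponent $s'$. Let $O$ list the numbers $\lceil-\log\mu(Q)\rceil$ for all dyadic cubes $Q$. Choose one of the above matrices with $\dim^O(M)>t$. Let $O'$ consist of $O$, the digits of $M$, and a Hausdorff oracle for $\pi_ME$.

By (K2), the cubes $Q\in\mathcal D_N$ with $K^{O'}(Q)\le-\log\mu(Q)-2\log N$ have total mass at most $N^{-2}$. By the Borel--Cantelli lemma there is $x\in E$ whose cubes $Q_N\in\mathcal D_N$ satisfy
$$K^{O'}(Q_N)\ge-\log\mu(Q_N)-2\log N\ge s'N-O(\log N)$$
for all large $N$. In the other direction, $K^O(Q_N)\le-\log\mu(Q_N)+O(\log N)$ by (K3), since at most $2^m$ cubes in $\mathcal D_N$ have mass at least $2^{-m}$.

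Let $c:=\pi_Mx$ and $\ell:=(M,c)$. Write $H$ and $H'$ for the quantities relative to $O$ and $O'$, and choose the ultrafilter so that $H'(c_1)=\dim^{O'}(c)\le u$. We have shown that $x$ is $s'$-Frostman and that $H'(x_1)=H(x_1)$. Since $O'$ computes $M$,
$$H(x_1|M_1)\ge H'(x_1)=H(x_1),\qquad H(x_1|\ell_1)\ge H'(x_1|c_1)\ge H(x_1)-u.$$
The first inequality says that $I(x_1:M_1)=0$, so $M$ is $t$-Frostman over $x_1$. The second says that $I(x_1:\ell_1)\le u$. Proposition \ref{prop-dual} gives $U(s',t)\le u$, and letting $s'\to s$ we get $U(s,t)\le u$. Since $T(s-u,u)$ is non-decreasing in $u$, it follows that $T(s-u,u)\ge t$. This proves Theorem \ref{thm-exceptional}.

\end{document}
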